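\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathscr A}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Liberation of Flat Bundles:\\ Level Statistics on Hyperbolic Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
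\maketitle

\begin{abstract}
We consider the Laplacian of a closed hyperbolic surface, twisted by a flat unitary bundle of rank $N$ drawn from the Atiyah--Bott--Goldman measure. As $N\to\infty$, its local eigenvalue statistics converge to the sine process, outside a set of energies of vanishing measure, and its level spacings follow the Gaudin--Mehta law. This is the large-rank version of the Bohigas--Giannoni--Schmit conjecture. The proof moves the holonomies by unitary Brownian motions constrained to respect the surface relation. At the scale of single eigenvalues, the induced flow of the Cauchy transform closes into an equation of Burgers type, and we identify its steady state along characteristics.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec intro}

Fix a unitary $N\times N$ matrix $U$, and let $-i\,d/dx$ act on the functions $\psi\colon\R\to\CC^N$ with $\psi(x+1)=U\psi(x)$. These are the sections of a flat bundle over a circle. The spectrum consists of the eigenangles of $U$, repeated periodically. Now draw $U$ from the Haar measure, and magnify the spectrum so that it has density one. By Dyson's computation (cf.\ \cite{Mehta}), it converges as $N\to\infty$ to the {\em sine process} $\Xi_{\sin}$, the determinantal point process with kernel
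\[ K_{\sin}(u,v)=\frac{\sin\pi(u-v)}{\pi(u-v)}. \]
This is also the bulk limit of the Gaussian unitary ensemble (GUE).

Over a flat torus the answer is different. The two holonomies commute, so the bundle splits into $N$ line bundles. The natural measure makes these independent, and the eigenvalues of the Laplacian do not repel. A single relation among the holonomies can therefore destroy random matrix statistics.

In this paper we show that they survive on every surface of higher genus. Let $X=\Gamma\backslash\HH$ be a closed orientable hyperbolic surface of genus $g\ge2$. For $U$ in $\mathcal M_N=\mathrm{Hom}(\Gamma,\mathrm U(N))$, let $\Delta_U\geq 0$ be the hyperbolic Laplacian on the functions $\psi\colon\HH\to\CC^N$ with $\psi(\gamma x)=U_\gamma\psi(x)$. Let $\lambda_1\le\lambda_2\le\cdots$ be its eigenvalues. The role of the Haar measure is played by the normalized symplectic volume of Atiyah, Bott and Goldman \cite{AB,Goldman}, whose conjugation-invariant lift to $\mathcal M_N$ we call $\PP_N$. It follows from Magee's work \cite{Magee} that the eigenvalues have asymptotic density $Nn(\lambda)$, where
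\[ n(\lambda)=(g-1)\tanh\left(\pi\sqrt{\lambda-\tfrac14}\right),\qquad \lambda>\tfrac14, \]
and $n(\lambda)=0$ for $\lambda\le\frac14$. The local statistics at the energy $\lambda$ are those of the point process
\[ \Xi_{N,\lambda}=\sum_p\delta_{Nn(\lambda)(\lambda_p-\lambda)}. \]

Bohigas, Giannoni and Schmit \cite{BGS} conjectured that a quantized chaotic system has the local statistics of a Gaussian ensemble. When a flat connection breaks time reversal, the predicted ensemble is the GUE \cite{BR}. For a single hyperbolic surface at high energy, the conjecture is out of reach. It is therefore studied at bounded energy, in random models with a large parameter: the genus, the degree of a cover, or the rank of a bundle. Our main theorem settles it for the last of these.

\begin{theorem}\label{thm main}
Let $X$ be any closed orientable hyperbolic surface, let $U$ have law $\PP_N$, and let $I\subset(\frac14,\infty)$ be a compact interval. For every bounded, vaguely continuous function $\Phi$ of a point configuration,
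\[ \lim_{N\to\infty}\int_I\big|\E\,\Phi(\Xi_{N,\lambda})-\E\,\Phi(\Xi_{\sin})\big|\,d\lambda=0. \]
\end{theorem}

The conjecture is usually stated for the histogram of spacings in one spectrum. Let $\mathrm D(u)$ be the Fredholm determinant of $1-K_{\sin}$ on $L^2(0,u)$. The probability measure $\mathrm D''(u)\,du$ is the {\em Gaudin--Mehta law}.

\begin{corollary}\label{cor gaps}
Let $\tilde\lambda_p=N\int_0^{\lambda_p}n(\lambda)\,d\lambda$. For every compact interval $I\subset(\frac14,\infty)$ of positive length, the empirical distribution of the spacings $\tilde\lambda_{p+1}-\tilde\lambda_p$ with $\lambda_p\in I$ converges weakly, in probability, to the Gaudin--Mehta law.
\end{corollary}

\begin{remark}
The absolute value in Theorem \ref{thm main} is inside the integral, so the statement concerns individual energies. It does allow an exceptional set of energies whose measure tends to zero, and we do not remove that set. The surface need not be generic, and may be arithmetic. We make no claim about random covers, Weil--Petersson surfaces, or bundles of fixed rank.
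\end{remark}

\begin{remark}
Rudnick \cite{Rudnick} found the random matrix variance for smooth linear statistics on surfaces of large genus. Naud \cite{Naud} treated random covers, and Marklof and Monk \cite{MM} treated twisted Laplacians. In these works the large parameter tends to infinity first, so the spectral window contains an unbounded number of eigenvalues. We know of no earlier universality theorem for a hyperbolic Laplacian at the scale of the mean spacing. The closest results at that scale concern random regular graphs \cite{OpenAI,HHW} and polynomials in Wigner matrices \cite{GHW}. In those models one can resample a few edges or entries. The surface relation leaves no comparable local move.
\end{remark}

Our plan has a parallel in the paper of Collins and Kemp \cite{CK} on the liberation of two projections. They rotate one projection by a free unitary Brownian motion and apply It\^o's formula. The Cauchy transform of the angle between the projections, with an atom removed, then obeys a closed equation
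\begin{equation}\label{eq CK}
\partial_tG=\partial_z\big[z(z-1)G^2-(az+b)G\big].
\end{equation}
Its steady state solves a quadratic equation. For projections of trace $\frac12$, they control the solution at the real axis by following characteristics back into the upper half-plane.

We liberate the generators of $\Gamma$ in a similar way, using only the part of the Brownian noise that preserves the relation. The flow of the Cauchy transform is again a quadratic conservation law, but it now involves infinitely many other traces. Our main step is to show that it closes after magnification by $N$. In suitable units, the magnified Cauchy transform $s(w)$ satisfies
\begin{equation}\label{eq Burgers}
\partial_ts=-\partial_w\big[s^2+\pi^2\rho^2\big]+\text{noise},
\end{equation}
where $\rho$ is the local density. Theorem \ref{thm closure} is the precise statement. Since the flow preserves $\PP_N$, every local limit is a steady state of Equation \ref{eq Burgers}, in the following sense.

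Let $\mathcal S$ be the space of holomorphic functions $s$ on $\CC\setminus\R$ with $s(\bar w)=\overline{s(w)}$ and $\Im s\le0$ on $\CC_+$, under locally uniform convergence. Let $\Xi_s$ be the measure in the Nevanlinna representation of $s$. The map $s\mapsto\Xi_s$ is vaguely continuous, and the sets $\{|s(i)|\le L\}$ are compact. Put
\begin{equation}\label{eq kappa}
\kappa_s(w,w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'}=\int\frac{\Xi_s(du)}{(w-u)(w'-u)^2},
\quad\text{so that}\quad |\kappa_s(w,w')|\le\frac{|s(w')|}{|\Im w|\,|\Im w'|}.
\end{equation}
A {\em test function at $w$} is a smooth, compactly supported function $F$ of finitely many values $s(w_1),\ldots,s(w_\ell)$, where $w_1=w$. Using Wirtinger derivatives, set
\[ \mathcal D_wF=\sum_l\big(\partial_lF\,\kappa_s(w,w_l)+\bar\partial_lF\,\kappa_s(w,\bar w_l)\big). \]

\begin{definition}
A random $s\in\mathcal S$ is a {\bf steady state} of density $\rho>0$ if $\Xi_s$ is almost surely integer-valued and, for all nonreal $w$ and all test functions $F$ at $w$,
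\begin{equation}\label{eq steady}
\E\big[(s(w)^2+\pi^2\rho^2)F+\mathcal D_wF\big]=0.
\end{equation}
\end{definition}

\begin{theorem}\label{thm unique}
If $s$ is a steady state of density $\rho$, then $\Xi_s$ is the sine process scaled to have intensity $\rho$.
\end{theorem}

\begin{remark}
Equation \ref{eq steady} is a form of the bulk loop equations. Bourgade and Huang \cite{BH} proved that loop equations characterize $\mathrm{Sine}_\beta$ for every rational $\beta$, and Theorem \ref{thm unique} is a version of their result for $\beta=2$. We prove it here, by characteristics, because we have no a priori moment bounds. The passage from quantum ergodicity to microscopic loop equations appears in \cite{GHW}, and a stationary flow is used to derive such equations in \cite{HHW}. The present model needs three further ingredients: control of a noise of infinite range (Lemma \ref{lem tail}), a proof that this noise moves the spectrum (Proposition \ref{prop elliptic}), and a substitute for a local law (Lemma \ref{lem Clark}).
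\end{remark}

The rest of Section \ref{sec intro} collects background. Section \ref{sec flow} constructs the flow and computes its action on the Cauchy transform. Section \ref{sec local} closes the equation at the microscopic scale. Section \ref{sec BGS} proves Theorem \ref{thm unique}, and then Theorem \ref{thm main} and Corollary \ref{cor gaps}. Throughout, $\tr=\frac1N\Tr$, while the trace and Hilbert--Schmidt norms $\|\cdot\|_1$ and $\|\cdot\|_\HS$ are not normalized. Constants $C$ never depend on $N$ or $U$.

\subsection{Random Flat Bundles}

Let $x_1,\ldots,x_{2g}$ be the standard generators $a_1,b_1,\ldots,a_g,b_g$ of $\Gamma$, with relator $r=\prod_ia_ib_ia_i^{-1}b_i^{-1}$. For $U\in\mathbb G=\mathrm U(N)^{2g}$ and a word $h$, write $U_h$ for the value of $h$ at $U$. Thus $\mathcal M_N=\{U\in\mathbb G\colon U_r=1\}$. Let $p_t$ be the heat kernel of $\mathrm{SU}(N)$. Sengupta \cite{Sengupta} proved that, on $\mathrm{SU}(N)^{2g}$, the probability measures proportional to
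\begin{equation}\label{eq YM}
p_t(U_r)\,dU
\end{equation}
converge weakly as $t\downarrow0$ to the lift of the normalized symplectic volume. Multiplying the generators by independent uniform phases gives the same statement on $\mathbb G$, with limit $\PP_N$.

Give $\mathfrak u(N)^{2g}$ the norm $|Z|^2=\sum_j\Tr Z_j^*Z_j$. Let $D_Z$ denote differentiation along $U_j\mapsto e^{\epsilon Z_j}U_j$. Write $\Ad(h)$ for conjugation by $U_h$ on $M_N(\CC)$, extended linearly in $h$. In terms of the Fox derivatives, defined by $\partial_jx_l=\delta_{jl}$ and $\partial_j(hh')=\partial_jh+h\,\partial_jh'$, we have
\begin{equation}\label{eq Fox}
(D_ZU_h)U_h^{-1}=\sum_j\Ad(\partial_jh)Z_j.
\end{equation}
The linearized relation is the operator $\mathsf RZ=\sum_j\Ad(\partial_jr)Z_j$. Each $\partial_jr$ is a difference of two words. Hence $\mathsf R$ and $\mathsf R^*$ annihilate scalar matrices, and
\[ \mathsf R\mathsf R^*=\sum_{j=1}^{2g}\Ad(2-r_j-r_j^{-1})=8g\,(1-\Ad\mathsf p) \]
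for certain words $r_j$. Here $\mathsf p=\frac12+\frac1{8g}\sum_j(r_j+r_j^{-1})$ is a symmetric probability measure. Let $\mathrm{gap}(U)$ be the smallest eigenvalue of $\mathsf R\mathsf R^*$ on traceless matrices, and let $\Omega_N=\{U\in\mathbb G\colon \mathrm{gap}(U)>\frac14\}$.

\begin{lemma}\label{lem typical}
Under $\PP_N$, $\tr U_\gamma\to0$ in probability for each $\gamma\ne1$ in $\Gamma$. Moreover $\PP_N(\mathrm{gap}\ge\frac12)\to1$.
\end{lemma}

\begin{proof}
Magee \cite{Magee} proved that $\E\Tr U_\gamma=O_\gamma(1)$ for $\gamma\ne1$ in the $\mathrm{SU}(N)$ model, and independent phases preserve this bound. So every limit in law of the random trace $\gamma\mapsto\tr U_\gamma$ has the regular trace as its mean. The regular trace is an extreme point, because the nontrivial conjugacy classes of $\Gamma$ are infinite. This proves the first claim.

Next, integrate the last $g-1$ pairs of generators out of Equation \ref{eq YM}, using Frobenius' formula $\iint\chi(x[u,v])\,du\,dv=\chi(x)/\chi(1)^2$ for the irreducible characters of $\mathrm{SU}(N)$. The first pair has density proportional to $\varphi_t([U_{a_1},U_{b_1}])$, where
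\[ \varphi_t=\sum_\chi e^{-tc_\chi}\chi(1)^{3-2g}\chi \]
and the $c_\chi\ge0$ are the Casimir eigenvalues. The commutator of two Haar unitaries has density $\sum_\chi\chi/\chi(1)$. Let $\zeta_N=\sum_\chi\chi(1)^{-2}$, which tends to $1$ by \cite{GLM}. The Cauchy--Schwarz inequality gives
\[ \iint|\varphi_t([u,v])-1|\,du\,dv\le\sqrt{\zeta_N(\zeta_N-1)} \]
for all $t$. Thus, under $\PP_N$, the law of $(U_{a_1},U_{b_1})$ is within $o(1)$ of the Haar measure in total variation.

By Hastings' theorem \cite{Hastings}, the norm of $\Ad(a_1+a_1^{-1}+b_1+b_1^{-1})$ on traceless matrices therefore tends to $2\sqrt3$ in probability. The words $r_1=a_1b_1a_1^{-1}$ and $r_2=a_1b_1a_1^{-1}b_1^{-1}a_1^{-1}$ are the conjugates of $b_1$ and $a_1^{-1}$ by $a_1b_1$. Hence $\mathrm{gap}\ge4-2\sqrt3-o(1)$ in probability, and $4-2\sqrt3>\frac12$.
\end{proof}

Call a deterministic sequence of points $U\in\mathcal M_N\cap\Omega_N$, with $N\to\infty$, {\bf regular} if $\tr U_\gamma\to0$ for all $\gamma\ne1$. We use Lemma \ref{lem typical} in the following form. If a quantity is uniformly bounded on $\mathcal M_N\cap\Omega_N$ and tends to zero along every regular sequence, then its $\PP_N$-integral over $\Omega_N$ tends to zero.

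The function $\mathrm{gap}$ is Lipschitz uniformly in $N$. So we may fix smooth cutoffs $\chi_N\colon\mathbb G\to[0,1]$, supported in $\Omega_N$ and equal to $1$ where $\mathrm{gap}\ge\frac12$, with $|\nabla\chi_N|\le C$.

\subsection{The Selberg Transform and the Principal Series}\label{sec Selberg}

We replace the Laplacian by a bounded function of it; see \cite{Helgason,Iwaniec} for the harmonic analysis. Fix a compact interval $I'\subset(\frac14,\infty)$ whose interior contains $I$. Take an even probability density $\phi\in C_c^\infty(\R)$, and set
\[ f(\lambda)=\left(\int\phi(u)\cos\Big(\epsilon u\sqrt{\lambda-\tfrac14}\Big)\,du\right)^2. \]
Then $f\ge1$ on $[0,\frac14]$. The function $\hat\phi^2$ vanishes at infinity and has a strict, nondegenerate global maximum at $0$. So we can fix $\epsilon$ so small that $f>0$ and $f'<0$ on $I'$, and no other point of $[0,\infty)$ is mapped into $f(I')$. Write
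\[ J=f(I),\qquad J'=f(I'),\qquad E=f(\lambda),\qquad \rho(E)=n(\lambda)/|f'(\lambda)|. \]

On $\HH$, the operator $f(\Delta)$ has a smooth radial kernel $K$ of finite range. Let $\mathcal F$ be a fundamental polygon. For a unitary representation $\pi$ of $\Gamma$ on $\mathcal H$, identify the equivariant functions with $L^2(\mathcal F)\otimes\mathcal H$. Then $f(\Delta)$ becomes the finite sum
\begin{equation}\label{eq Y}
Y^\pi=\sum_\gamma K_\gamma\otimes\pi(\gamma),
\end{equation}
where $K_\gamma=K_{\gamma^{-1}}^*$ is the trace class operator on $L^2(\mathcal F)$ with kernel $K(x,\gamma y)$.

Let $\A$ be the algebraic tensor product of the trace class of $L^2(\mathcal F)$ with $\CC\Gamma$. Each $A\in\A$ defines an operator $A^\pi$ as in Equation \ref{eq Y}, and we drop the superscript when $\pi=U$. We call $A=vv'^*\otimes\gamma$ {\em elementary}, and put $|A|=\|v\|\|v'\|$. This number bounds $\|A\|$, $N^{-1/2}\|A\|_\HS$ and $N^{-1}\|A\|_1$.

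In the regular representation, $\A$ acts on $L^2(\HH)$ and commutes with $\Gamma$. The commutant of $\Gamma$ carries the semifinite trace $\tau$ with $\tau(\sum_\gamma A_\gamma\otimes\gamma)=\Tr A_1$. Along a regular sequence,
\begin{equation}\label{eq moments}
\tr A\to\tau(A),\qquad A\in\A.
\end{equation}

Let $\pi_\lambda$, $\lambda>\frac14$, be the spherical principal series of $\mathrm{PSL}_2(\R)$. In Bargmann's model \cite{Bargmann}, all the $\pi_\lambda$ act on $\ell^2(\Z)$. The rotation by $\vartheta$ about a base point $o\in\HH$ multiplies $e_l$ by $e^{il\vartheta}$. The generators of the translations through $o$ are the closures of the operators $cS_\lambda-\bar cS_\lambda^*$, $c\in\CC$, on finite sequences, where
\begin{equation}\label{eq ladder}
S_\lambda e_l=\sqrt{\lambda+l(l+1)}\;e_{l+1}.
\end{equation}
The function $\psi_\lambda(ho)=\mathrm{area}(X)^{-1/2}\pi_\lambda(h)e_0$ is an equivariant eigenfunction of $\Delta$. It is a unit vector of $L^2(\mathcal F)\otimes\ell^2(\Z)$, and $Y^{\pi_\lambda}\psi_\lambda=f(\lambda)\psi_\lambda$. For $A\in\A$ and $E=f(\lambda)\in J'$, put
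\[ \alpha_A(E)=\langle A^{\pi_\lambda}\psi_\lambda,\psi_\lambda\rangle. \]
This is the pairing of the kernel of $A$ with the spherical function, so it is smooth in $E$. We use two facts.

\begin{itemize}
\item[(1)] By the spherical Plancherel theorem, the finite complex measure $B\mapsto\tau(A\,1_B(Y))$ has density $\alpha_A\rho$ on $J'$.
\item[(2)] Cowling and Steger \cite{CS} proved that each $\pi_\lambda$ remains irreducible when restricted to the lattice $\Gamma$. Since $L^2(\HH)$ is a direct integral of the $\pi_\lambda$ with multiplicity one, a bounded operator on $L^2(\HH)$ that commutes with $\Gamma$ and $\Delta$ is a function of $\Delta$.
\end{itemize}

By (1), the Cauchy transform $m_A(z)=\tau(A(z-Y)^{-1})$ extends continuously to the interior of $J'$ from either side. Its boundary values have the form
\begin{equation}\label{eq boundary}
m_A(E\pm i0)=H_A(E)\mp i\pi\rho(E)\alpha_A(E).
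\end{equation}
For elementary $A$ with $\gamma$ in a fixed finite set, $\alpha_A$ has $C^1$ norm at most $C|A|$, and so $|m_A|\le C|A|$ near $J$.

\section{The Flow of the Cauchy Transform}\label{sec flow}

\subsection{Brownian Motion Subject to a Relation}

On $\Omega_N$ the operator $\mathsf R$ has constant rank, so the orthogonal projection $\Pi$ onto its kernel is smooth in $U$. With $\theta=1-\frac1{32g}$,
\begin{equation}\label{eq Pik}
\Pi_k=\Big(1-\frac{\mathsf R^*\mathsf R}{8g}\Big)^k\qquad\text{satisfies}\qquad\|\Pi_k-\Pi\|\le\theta^k.
\end{equation}
Let $(Z_a)$ be an orthonormal basis of $\mathfrak u(N)^{2g}$, and write $D_a=D_{Z_a}$. Define
\[ \mathcal LF=\sum_{a,b}D_a(\Pi_{ab}D_bF),\qquad \mathcal C(F,F')=\sum_{a,b}\Pi_{ab}\,D_aF\,D_bF'. \]
If $\Pi$ were the identity, $\mathcal L$ would generate $2g$ independent unitary Brownian motions. The projection discards the part of the noise that would change $U_r$. We need stationarity only in its infinitesimal form.

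\begin{lemma}\label{lem stationary}
If $F,F'$ are smooth on $\mathbb G$ and $F$ is supported in $\Omega_N$, then $\E[F\,\mathcal LF'+\mathcal C(F,F')]=0$.
\end{lemma}

\begin{proof}
The vector fields $D_a$ preserve the Haar measure, and $\Pi$ annihilates the gradient of $p_t(U_r)$. Integration by parts gives the identity for the measures of Equation \ref{eq YM}. Now let $t\downarrow0$.
\end{proof}

Choose a word for each $\gamma$ in Equation \ref{eq Y}, compatibly with inversion. This extends $Y$ to a smooth self-adjoint function on $\mathbb G$, with
\begin{equation}\label{eq DY bounds}
\|D_ZY\|_\HS\le C|Z|,\qquad\|D_ZY\|_1\le C\sqrt N\,|Z|.
\end{equation}
For nonreal $z$, put
\[ G(z)=(z-Y)^{-1},\qquad m^N_A(z)=\tr(AG(z)),\qquad\Lambda(z)=-\Tr\log(1-Y/z). \]
Since $m_Y^N(z)/z=-\partial_z\Lambda(z)/N$, the drift of the Cauchy transform is in conservation form, as in Equation \ref{eq CK}:
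\[ \frac1N\,\mathcal L\,\frac{m^N_Y(z)}z=-\partial_z\mathcal Q(z),\qquad \mathcal Q(z)=\frac1{N^2}\,\mathcal L\Lambda(z). \]
From $D_Z\Lambda=\Tr(G\,D_ZY)$ and the chain rule,
\begin{equation}\label{eq Q}
\mathcal Q(z)=\tr\Big(G\,\frac{\mathcal LY}N\Big)+\frac1{N^2}\sum_a\Tr\big(G\,D_{\Pi Z_a}Y\,G\,D_{Z_a}Y\big).
\end{equation}
Let $\mathcal Q_k(z)$ be the same expression with $\Pi_k$ in place of $\Pi$ in the last sum. From now on, all quantities are evaluated at points of $\mathcal M_N\cap\Omega_N$.

\subsection{The Linear Term}

\begin{lemma}\label{lem drift}
There is $B\in\A$ such that $\frac1N\mathcal LY=B+\sum_\gamma K_\gamma\otimes M_\gamma$, where $\tr(M_\gamma^*M_\gamma)$ is uniformly bounded and tends to zero along every regular sequence.
\end{lemma}

\begin{proof}
Let $(Z_c)$ be an orthonormal basis of $\mathfrak u(N)$. For every matrix $M$,
\begin{equation}\label{eq Casimir}
\sum_cZ_cMZ_c=-\Tr(M)1,\qquad\sum_c\Tr(MZ_c)Z_c=-M.
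\end{equation}
For an operator $\mathsf T$ on the Hilbert space $M_N(\CC)$, set
\[ \mathsf t(\mathsf T)=-\frac1N\sum_c(\mathsf TZ_c)Z_c,\qquad\mathsf t'(\mathsf T)=-\frac1N\sum_cZ_c(\mathsf TZ_c). \]
These maps send $Z\mapsto MZM'$ to $M\tr M'$ and to $M'\tr M$. They are thus the two normalized partial traces, and are contractions for the operator norms.

Call $\mathsf T$ {\em tame} if it is a norm limit, uniformly in $N$ and $U$, of operators $\Ad(\xi)$ with fixed $\xi\in\CC\Gamma$. The blocks of $\Pi$ are tame by Equation \ref{eq Pik}. So are those of the pseudo-inverse $\mathsf R^+=\frac1{8g}\sum_{k\ge0}\mathsf R^*\Ad(\mathsf p)^k$. Along a regular sequence, both partial traces of $\Ad(\gamma)$ tend to zero in norm when $\gamma\ne1$. Hence, for tame $\mathsf T$, the matrices $\mathsf t(\mathsf T)$ and $\mathsf t'(\mathsf T)$ converge in norm to the same scalar, which does not depend on the sequence.

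For a word $h$ we have
\[ \mathcal LU_h=\sum_{a,b}\Pi_{ab}D_aD_bU_h+D_\beta U_h,\qquad\beta=\sum_a(D_a\Pi)Z_a. \]
The first sum is a finite signed sum of terms
\[ \sum_cU_{h_1}(\Pi_{jl}Z_c)U_{h_2}Z_cU_{h_3}=-N\,U_{h_1}\,\mathsf t\big(\Pi_{jl}\Ad(h_2^{-1})\big)\,U_{h_2}U_{h_3}, \]
where $h=h_1h_2h_3$ and $\Pi_{jl}$ is a block of $\Pi$. It therefore equals $N(b_hU_h+o(1))$ for a scalar $b_h$.

To bound $\beta$, use $D_Z\Pi=-\mathsf R^+(D_Z\mathsf R)\Pi-\Pi(D_Z\mathsf R^*)(\mathsf R^+)^*$. For any word $h'$, the derivative $D_Z\Ad(h')$ sends $M$ to the commutator $[(D_ZU_{h'})U_{h'}^{-1},\Ad(h')M]$. By Equation \ref{eq Fox}, each component of $\beta$ is then a finite sum of terms
\[ \mathsf T_1\sum_c[\Ad(\gamma)Z_c,\mathsf T_2Z_c]=N\,\mathsf T_1\big((\mathsf t-\mathsf t')(\mathsf T_2\Ad(\gamma^{-1}))\big) \]
with $\mathsf T_1,\mathsf T_2$ tame. Each is $o(N)$ in the normalized Hilbert--Schmidt norm. The same formulas give the uniform bound, and we take $B=\sum_\gamma b_\gamma K_\gamma\otimes\gamma$.
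\end{proof}

\subsection{The Quadratic Term}

Combine Equation \ref{eq Fox} with the singular value decompositions of the $K_\gamma$. This gives an expansion
\begin{equation}\label{eq DY}
D_ZY=\sum_iV_i\,Z_{j(i)}\,W_i,\qquad V_i=v_i\otimes U_{\gamma_i},\quad W_i=v_i'^*\otimes U_{\gamma_i'}.
\end{equation}
The vectors $v_i,v_i'\in L^2(\mathcal F)$ do not depend on $N$, they satisfy $\sum_i\|v_i\|\|v_i'\|<\infty$, and the group elements range over a finite set.

Let $\mathsf M=(\Ad M_{jl})$, where $M_{jl}=\sum_hM_{jl}(h)\,h\in\R\Gamma$. For $\omega=(i,i',h)$, define
\[ c_\omega=-M_{j(i)j(i')}(h),\qquad A_\omega=V_iU_hW_{i'},\qquad A'_\omega=V_{i'}U_h^*W_i. \]
We regard $A_\omega$ and $A'_\omega$ as elementary members of $\A$. Then $\sum_\omega|c_\omega||A_\omega||A'_\omega|<\infty$. By Equation \ref{eq Casimir}, for all bounded $T,T'$,
\begin{align}
\sum_a\Tr\big(T\,D_{\mathsf MZ_a}Y\,T\,D_{Z_a}Y\big)&=\sum_\omega c_\omega\Tr(A_\omega T)\Tr(A'_\omega T),\label{eq split}\\
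\sum_a\Tr(T\,D_{\mathsf MZ_a}Y)\Tr(T'D_{Z_a}Y)&=\sum_\omega c_\omega\Tr(TA_\omega T'A'_\omega).\label{eq merge}
\end{align}
Write $c_\omega^k$ for the coefficients of $\mathsf M=\Pi_k$. Equation \ref{eq split} gives
\begin{equation}\label{eq Qk}
\mathcal Q_k(z)=\tr\Big(G(z)\frac{\mathcal LY}N\Big)+\sum_\omega c^k_\omega\,m^N_{A_\omega}(z)\,m^N_{A'_\omega}(z).
\end{equation}

The next result identifies the coefficient that will play the part of $z(z-1)$ in Equation \ref{eq CK}. Its positivity is essential, since noise that only conjugates $U$ has no effect on the spectrum.

\begin{proposition}\label{prop elliptic}
The functions $a_k=\sum_\omega c^k_\omega\,\alpha_{A_\omega}\alpha_{A'_\omega}$ are bounded on $J$, and decrease to a function $a$ that is strictly positive everywhere on $J$.
\end{proposition}

\begin{proof}
Boundedness follows from $|\alpha_A|\le|A|$. Fix $E=f(\lambda)$, and evaluate $V_i$, $W_i$, $\mathsf R$ and $\Pi_k$ in the representation $\pi_\lambda$. The last two now act on $2g$-tuples of Hilbert--Schmidt operators on $\ell^2(\Z)$. Let $\Psi=\psi_\lambda\psi_\lambda^*$, and define trace class operators $\mathcal J_j=\sum_{i\colon j(i)=j}W_i\Psi V_i$. Then
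\begin{equation}\label{eq current}
\Big\langle\sum_iV_iZ_{j(i)}W_i\,\psi_\lambda,\psi_\lambda\Big\rangle=\sum_j\Tr(\mathcal J_jZ_j).
\end{equation}
For skew-adjoint $Z$, the operator on the left is the derivative of a self-adjoint family. So this number is real, and hence $\mathcal J_j^*=-\mathcal J_j$. Since $\alpha_A\alpha_{A'}=\Tr(\Psi A\Psi A')$, we get
\[ a_k(E)=-\sum_j\Tr\big(\mathcal J_j(\Pi_k\mathcal J)_j\big)=\langle\Pi_k\mathcal J,\mathcal J\rangle. \]
As $0\le\mathsf R^*\mathsf R\le8g$, this decreases to the squared norm of the projection of $\mathcal J$ onto $\ker\mathsf R$. It remains to find a Hilbert--Schmidt tuple $Z\in\ker\mathsf R$ for which Equation \ref{eq current} is nonzero.

We obtain it by varying $\lambda$. The $\lambda$-derivatives of the weights in Equation \ref{eq ladder} are $O(1/(1+|l|))$, so $(S_{\lambda'}-S_\lambda)/(\lambda'-\lambda)$ converges in Hilbert--Schmidt norm as $\lambda'\to\lambda$. By Duhamel's formula, the same holds for $(\pi_{\lambda'}(h)-\pi_\lambda(h))/(\lambda'-\lambda)$ when $h$ is a translation through $o$. It then holds for every $h\in\mathrm{PSL}_2(\R)$, because the rotations act independently of $\lambda$. Call the limit $\dot\pi(h)$, and set $Z_j=\dot\pi(x_j)\pi_\lambda(x_j)^{-1}$.

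Differentiating $\pi_\lambda(r)=1$ gives $\mathsf RZ=0$. Differentiating Equation \ref{eq Y} gives $\partial_\lambda Y^{\pi_\lambda}=\sum_iV_iZ_{j(i)}W_i$. Finally, $\psi_\lambda$ is continuous in $\lambda$, and
\[ \big\langle(Y^{\pi_{\lambda'}}-Y^{\pi_\lambda})\psi_{\lambda'},\psi_\lambda\big\rangle=(f(\lambda')-f(\lambda))\,\langle\psi_{\lambda'},\psi_\lambda\rangle. \]
Hence the value of Equation \ref{eq current} is $f'(\lambda)\ne0$.
\end{proof}

\section{Local Properties of the Flow}\label{sec local}

Let $(\psi_p)$ be an orthonormal eigenbasis of $\Delta_U$. The eigenvalues of $Y$ are $y_p=f(\lambda_p)\ge0$, and $\frac1N\sum_py_p\le C$. Write $A_{pq}=\langle A\psi_q,\psi_p\rangle$. For $E\in J$, the magnified Cauchy transform is
\begin{equation}\label{eq sN}
s_N(w)=\frac{m^N_Y(E+w/N)-H_Y(E)}E.
\end{equation}
We suppress its dependence on $E$. It belongs to $\mathcal S$, and
\[ \Xi_{s_N}=\sum_p\frac{y_p}E\,\delta_{u_p},\qquad u_p=N(y_p-E). \]
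Our aim is to express every term of the flow through $s_N$.

\subsection{Quantum Ergodicity}

The following lemma is a large-rank counterpart of the large-volume quantum ergodicity theorem of Le Masson and Sahlsten \cite{LS}.

\begin{lemma}\label{lem QE}
For $A\in\A$, along every regular sequence,
\[ \lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\substack{y_p,y_q\in J'\\|y_p-y_q|\le\delta}}\big|A_{pq}-\delta_{pq}\alpha_A(y_p)\big|^2=0. \]
\end{lemma}

\begin{proof}
The measures
\[ \frac1N\sum_py_p\delta_{y_p},\qquad\frac1N\sum_pA_{pp}\delta_{y_p},\qquad\frac1N\sum_{p,q}|A_{pq}|^2\delta_{(y_p,y_q)} \]
have uniformly bounded supports and total variations. Their moments converge by Equation \ref{eq moments}, so they converge weakly. On $J'$, the first two limits have densities $E\rho$ and $\alpha_A\rho$. Since $|A_{pp}|\le C$, no mass accumulates at the endpoints of $J'$.

The third limit is the joint spectral measure of $A\in L^2(\tau)$ for left and right multiplication by $Y$. Let $e=1_{J'}(Y)$ on $L^2(\HH)$. By the mean ergodic theorem, the mass of this measure on the diagonal of $J'\times J'$ is $\tau(A_0^*A_0)$, where
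\[ A_0=\lim_{T\to\infty}\frac1T\int_0^T\exp(itY)\,eAe\,\exp(-itY)\,dt. \]
The operator $A_0=eA_0e$ is bounded, and commutes with $\Gamma$ and $Y$. By the choice of $f$, it commutes with $\Delta$. Fact (2) of Section \ref{sec Selberg} shows that it is a function of $Y$, and fact (1) identifies it as $\alpha_A(Y)e$. So the diagonal mass is $\mathcal I=\int_{J'}|\alpha_A|^2\rho\,dE$. Expanding the square bounds the limit in the lemma by $\mathcal I-2\mathcal I+\mathcal I=0$.
\end{proof}

\subsection{Closing the Equation}

Lemma \ref{lem QE} has no rate, and we have no pointwise bound on $s_N$. We compensate by integrating in the energy against a suitable weight. For nonreal $\zeta$ with $|\zeta|\le\frac12\min J$, let
\[ \nu_\zeta(dE)=\frac{1_J(E)\,dE}{1+|m_Y^N(E+\zeta)|^2}. \]
The next estimate is a form of the $L^2$ bound for normalized Cauchy transforms that goes back to Clark \cite{Clark}. It is uniform as $\zeta$ approaches the real axis.

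\begin{lemma}\label{lem Clark}
For every trace class operator $A$ on $L^2(\mathcal F)\otimes\CC^N$,
\[ \int|m^N_A(E+\zeta)|^2\,\nu_\zeta(dE)\le C\Big(|\tr A|^2+\frac1N\sum_py_p|A_{pp}|^2\Big). \]
Moreover, the set of $E$ with $|m_Y^N(E+\zeta)|>L$ has measure at most $C/L$. The constants do not depend on $\zeta$.
\end{lemma}

\begin{proof}
We may assume $\Im\zeta>0$. Let $y$ be a bounded real function on a finite measure space $(\Sigma,\mu)$. For $\varphi\in L^2(\mu)$, put $\mathcal T_\varphi(z)=\int\varphi\,(z-y)^{-1}d\mu$. Consider the operator $T\xi=y\xi-i\langle\xi,1\rangle1$. Solving $(z-T)\xi=\varphi$ gives
\[ \frac{\mathcal T_\varphi(z)}{1+i\mathcal T_1(z)}=\langle(z-T)^{-1}\varphi,1\rangle=-i\int_0^\infty e^{izt}\langle e^{-itT}\varphi,1\rangle\,dt,\qquad z\in\CC_+. \]
Also $\frac d{dt}\|e^{-itT}\varphi\|^2=-2|\langle e^{-itT}\varphi,1\rangle|^2$. Plancherel's theorem therefore yields
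\begin{equation}\label{eq Clark}
\int_\R\frac{|\mathcal T_\varphi(E+\zeta)|^2}{1+|\mathcal T_1(E+\zeta)|^2}\,dE\le2\pi\|\varphi\|^2_{L^2(\mu)}.
\end{equation}
Let $\mu$ give mass $y_p/N$ to the index $p$, and let $\varphi(p)=A_{pp}$. Then $\mathcal T_1=m^N_Y$, and
\begin{equation}\label{eq zmA}
z\,m_A^N(z)=\tr A+\frac1N\sum_p\frac{y_pA_{pp}}{z-y_p}=\tr A+\mathcal T_\varphi(z).
\end{equation}
This proves the first claim. For the second, apply Equation \ref{eq Clark} to $\mu/L$ and $\varphi=1$.
\end{proof}

\begin{lemma}\label{lem affine}
Fix nonreal $w,w'$, and write $z=E+w/N$ and $z'=E+w'/N$. For $A,A'\in\A$, along every regular sequence,
\begin{gather}
\int\big|m_A^N(z)-H_A(E)-\alpha_A(E)s_N(w)\big|^2\,\nu_{w/N}(dE)\to0,\label{eq one}\\
\int_J\big|N^{-3}\Tr\big(G(z)AG(z')^2A'\big)-\alpha_A(E)\alpha_{A'}(E)\,\kappa_{s_N}(w,w')\big|\,dE\to0.\label{eq two}
\end{gather}
\end{lemma}

\begin{proof}
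Let $\varphi$ be smooth, supported in $J'$, and equal to $1$ near $J$. In Equation \ref{eq zmA}, write
\begin{align*}
A_{pp}=\alpha_A(E)&+\varphi(y_p)\big(A_{pp}-\alpha_A(y_p)\big)\\
&+\varphi(y_p)\big(\alpha_A(y_p)-\alpha_A(E)\big)+(1-\varphi(y_p))\big(A_{pp}-\alpha_A(E)\big).
\end{align*}
The first term contributes $\alpha_A(E)m_Y^N(z)$. The contribution of the second tends to zero in $L^2(\nu_{w/N})$, by Lemmas \ref{lem QE} and \ref{lem Clark}. The last two remain bounded after division by $z-y_p$. The limiting measures in the proof of Lemma \ref{lem QE} have no atom at $E$. So these two contributions, together with $\tr A$, converge boundedly to a function $R_A(E)$ that does not depend on $w$.

The same decomposition, applied to the limiting measures, gives
\[ E\,m_A(E\pm i0)=\alpha_A(E)\,m_Y(E\pm i0)+R_A(E). \]
Hence $R_A=EH_A-\alpha_AH_Y$, and Equation \ref{eq one} follows.

The trace term in Equation \ref{eq two} equals
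\[ \sum_{p,q}\frac{A_{qp}A'_{pq}}{(w-u_q)(w'-u_p)^2},\qquad\text{and}\qquad\int_\R\frac{dE}{|w-u_q||w'-u_p|^2}\le\frac C{N(1+N|y_p-y_q|)}. \]
We have $\sum_{p,q}|A_{qp}A'_{pq}|\le\|A\|_\HS\|A'\|_\HS\le CN$. Fix $\delta<\frac12\mathrm{dist}(J,\partial J')$. The pairs with $|y_p-y_q|>\delta$ contribute $O(1/N)$ in $L^1(J)$. So do the remaining pairs outside $J'\times J'$, for which both points are at distance at least $\delta$ from $J$.

For all other pairs, Lemma \ref{lem QE} and the Cauchy--Schwarz inequality let us replace $A_{qp}A'_{pq}$ by $\delta_{pq}\alpha_A(y_p)\alpha_{A'}(y_p)$. The error vanishes in $L^1(J)$ as $N\to\infty$ and then $\delta\to0$. Finally,
\[ \Big|\alpha_A(y_p)\alpha_{A'}(y_p)-\alpha_A(E)\alpha_{A'}(E)\frac{y_p}E\Big|\le C\frac{|u_p|}N. \]
Comparing with Equation \ref{eq kappa} leaves a further error $O(1/N)$ in $L^1(J)$.
\end{proof}

We must also pass from $\Pi_k$ to $\Pi$. The bound of Equation \ref{eq Pik} does not suffice, because $\|G\|$ can be of order $N$. We use the positivity of the random walk $\mathsf p$.

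\begin{lemma}\label{lem tail}
If $N^{-2}\le|\Im\zeta|$ and $|\zeta|\le\frac12\min J$, then for all $k\geq0$
\[ \int|\mathcal Q(E+\zeta)-\mathcal Q_k(E+\zeta)|\,\nu_\zeta(dE)\le C(\theta^k+N^{-1/2}), \]
with $C$ independent of $k$ and $\zeta$.
\end{lemma}

\begin{proof}
Let $h$ be a random element of $\Gamma$ with law $\mathsf p^{*l}$, and write $\mathbf E$ for its expectation. On traceless matrices, $0\le\Ad\mathsf p\le\theta$. So, for unit vectors $\xi,\xi'\in\CC^N$,
\[ \mathbf E|\langle U_h\xi,\xi'\rangle|^2=\big\langle\Ad(\mathsf p)^l(\xi\xi^*),\xi'\xi'^*\big\rangle\le\theta^l+\frac1N. \]
Let $A=vv'^*\otimes\gamma h\gamma'$, with $\gamma,\gamma'$ fixed. It follows that $\mathbf E|A_{pp}|^2$ and $\mathbf E|\tr A|^2$ are at most $(\theta^l+1/N)|A|^2$. Lemma \ref{lem Clark} gives
\begin{equation}\label{eq walk}
\mathbf E\int|m_A^N(E+\zeta)|^2\,\nu_\zeta(dE)\le C\Big(\theta^l+\frac1N\Big)|A|^2.
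\end{equation}
The same bound holds with $h^{-1}$ in place of $h$, since $\mathsf p$ is symmetric.

Now $\Pi_l-\Pi_{l+1}=\frac1{8g}\mathsf R^*\Ad(\mathsf p)^l\mathsf R$. Up to the factor $\frac1{8g}$, each of its blocks comes from a signed sum of four two-sided translates of $\mathsf p^{*l}$. Equations \ref{eq split} and \ref{eq walk}, with the Cauchy--Schwarz inequality, give
\[ \int|\mathcal Q_l-\mathcal Q_{l+1}|\,d\nu_\zeta\le C\Big(\theta^l+\frac1N\Big)\Big(\sum_i\|v_i\|\|v_i'\|\Big)^2. \]
Sum this over $k\le l<\sqrt N$. For $l\ge\sqrt N$, Equations \ref{eq Pik}, \ref{eq DY bounds} and \ref{eq Q} give the pointwise bound $|\mathcal Q-\mathcal Q_l|\le C\theta^l\|G\|^2\le C\theta^{\sqrt N}N^4$, which is $O(N^{-1/2})$.
\end{proof}

We can now give the precise form of Equation \ref{eq Burgers}.

\begin{theorem}\label{thm closure}
Fix nonreal $w,w'$, and let $z=E+w/N$. The integrals
\begin{gather}
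\int\Big|\mathcal Q(z)-a(E)\big(s_N(w)^2+\pi^2\rho(E)^2\big)\Big|\,\nu_{w/N}(dE),\label{eq closure 1}\\
\int_J\Big|N^{-2}\,\mathcal C\big(\Lambda(z),s_N(w')\big)-a(E)\,\kappa_{s_N}(w,w')\Big|\,dE\label{eq closure 2}
\end{gather}
are uniformly bounded on $\mathcal M_N\cap\Omega_N$ for large $N$, and tend to zero along every regular sequence.
\end{theorem}

\begin{proof}
Define a quadratic polynomial in $s$, with coefficients depending on $E$, by
\[ P_k(s)=H_B+\alpha_Bs+\sum_\omega c_\omega^k(H_{A_\omega}+\alpha_{A_\omega}s)(H_{A'_\omega}+\alpha_{A'_\omega}s). \]
Its leading coefficient is $a_k$. Apply Equation \ref{eq one} to each term of Equation \ref{eq Qk}. Lemma \ref{lem Clark} disposes of the remainder in Lemma \ref{lem drift}, and dominates the term indexed by $\omega$ by $C|c_\omega^k||A_\omega||A'_\omega|$. Hence, for fixed $k$,
\begin{equation}\label{eq Pk}
\int|\mathcal Q_k(z)-P_k(s_N(w))|\,d\nu_{w/N}\to0.
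\end{equation}

We determine the other two coefficients from stationarity at the macroscopic scale. Let
\[ q_k=m_B+\sum_\omega c_\omega^k\,m_{A_\omega}m_{A'_\omega}. \]
Fix a small $\eta>0$ and let $z_0=E\pm i\eta$. Then $\E[\chi_N\mathcal Q_k(z_0)]\to q_k(z_0)$, by Lemmas \ref{lem typical} and \ref{lem drift}. By Lemma \ref{lem stationary} and Equation \ref{eq DY bounds},
\[ \E[\chi_N\mathcal Q(z_0)]=-N^{-2}\,\E\,\mathcal C(\chi_N,\Lambda(z_0))\to0. \]
Moreover, $\E\sup_{E\in J}|m_Y^N(z_0)|^2$ converges to $\sup_{E\in J}|m_Y(z_0)|^2$, which is bounded independently of $\eta$. Lemma \ref{lem tail} and Fatou's lemma now give $\int_J|q_k(E\pm i\eta)|\,dE\le C\theta^k$. Let $\eta\downarrow0$ and use Equation \ref{eq boundary}:
\[ \int_J|P_k(\pm i\pi\rho(E))|\,dE\le C\theta^k. \]
The difference $P_k(s)-a_k(s^2+\pi^2\rho^2)$ is affine in $s$, and $\rho$ is bounded above and below on $J$. So both coefficients of this difference are $O(\theta^k)$ in $L^1(J)$. Combining this with Equation \ref{eq Pk} and Lemma \ref{lem tail}, the upper limit of Equation \ref{eq closure 1} is at most $C\theta^k+C\int_J(a_k-a)\,dE$. This tends to zero with $k$, by Proposition \ref{prop elliptic}.

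For Equation \ref{eq closure 2}, put $z'=E+w'/N$ and note that
\[ D_Zs_N(w')=\frac{z'}{EN}\Tr\big(G(z')^2D_ZY\big). \]
Since $G(z)=(1+YG(z))/z$ and $\|G(z')\|\le CN$, Equation \ref{eq DY bounds} gives
\[ |\nabla\Lambda(z)|\le C\big(\sqrt N+\|YG(z)\|_\HS\big),\qquad|\nabla s_N(w')|\le C\big(\sqrt N+\|YG(z')\|_\HS\big). \]
Also $\int_\R\|YG(z)\|_\HS^2\,dE=\pi N\sum_py_p^2/|\Im w|\le CN^2$. Hence
\begin{equation}\label{eq gradients}
\int_J\big(|\nabla\Lambda(z)|^2+|\nabla s_N(w')|^2\big)\,dE\le CN^2.
\end{equation}
Replacing $\Pi$ by $\Pi_k$ in $N^{-2}\mathcal C(\Lambda(z),s_N(w'))$ therefore costs $C\theta^k$ in $L^1(J)$. By Equation \ref{eq merge}, the result is
\[ \frac{z'}E\sum_\omega c^k_\omega\,N^{-3}\Tr\big(G(z)A_\omega G(z')^2A'_\omega\big). \]
The proof of Equation \ref{eq two} bounds each term in $L^1(J)$ by $C|c^k_\omega||A_\omega||A'_\omega|$. So the sum differs from $a_k\kappa_{s_N}(w,w')$ by $o(1)$ in $L^1(J)$.

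It remains to replace $a_k$ by $a$. The functions $a_k$ are continuous, so the decreasing sequence of Proposition \ref{prop elliptic} gives only an upper semicontinuous limit, and we argue with the last two estimates instead. They show that $\kappa_{s_N}(w,w')$ may be paired with any fixed $a_k$, and Lemma \ref{lem uniform} below shows that $a_k\to a$ uniformly. Since $\int_J|\kappa_{s_N}(w,w')|\,dE\le\frac CN\sum_py_p\le C$, the convergence of Equation \ref{eq closure 2} follows.

The uniform bounds follow from this last inequality, Equation \ref{eq gradients}, and Lemmas \ref{lem drift}, \ref{lem Clark} and \ref{lem tail} with $k=0$.
\end{proof}

\begin{lemma}\label{lem uniform}
On $J$ we have $0\le a_k-a\le C\theta^k$.
\end{lemma}

\begin{proof}
Take any regular sequence, and $l>k$. Apply Equation \ref{eq merge} with $\mathsf M=\Pi_k-\Pi_l$ and $T=T'=\psi_p\psi_p^*$. By Equations \ref{eq Pik} and \ref{eq DY bounds},
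\[ \Big|\sum_\omega(c_\omega^k-c_\omega^l)(A_\omega)_{pp}(A'_\omega)_{pp}\Big|\le C\theta^k. \]
Average over the $y_p$ in an arbitrary subinterval of $J'$, and use Lemma \ref{lem QE}. The $\rho$-weighted average of the continuous function $a_k-a_l$ over that subinterval is then at most $C\theta^k$. So $a_k-a_l\le C\theta^k$ pointwise. Let $l\to\infty$.
\end{proof}

\subsection{The Steady-State Equation}

\begin{corollary}\label{cor approximate}
For every nonreal $w$ and every test function $F$ at $w$, evaluated at $s_N$,
\[ \int_Ja(E)\,\Big|\E\big[(s_N(w)^2+\pi^2\rho(E)^2)F+\mathcal D_wF\big]\Big|\,dE\to0. \]
\end{corollary}

\begin{proof}
Let $z=E+w/N$. Lemma \ref{lem stationary}, applied to $\chi_NF$ and $\Lambda(z)$, gives
\[ \E\big[\chi_NF\mathcal Q(z)+\chi_NN^{-2}\mathcal C(F,\Lambda(z))+FN^{-2}\mathcal C(\chi_N,\Lambda(z))\big]=0. \]
By Equation \ref{eq gradients}, the last term is $O(1/N)$ in $L^1(J)$. On the support of $F$ the value $s_N(w)$ is bounded, so $|F|\,dE\le C\nu_{w/N}(dE)$ on $J$. Theorem \ref{thm closure} thus applies to the first term, and by the chain rule to the second. With Lemma \ref{lem typical}, this proves the claim with a factor $\chi_N$ inside the expectation. The factor may be removed, because the integrand is bounded by Equation \ref{eq kappa}.
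\end{proof}

\section{The Bohigas--Giannoni--Schmit Conjecture for Flat Bundles}\label{sec BGS}

\subsection{Uniqueness by Characteristics}

Replacing $s(w)$ by $s(w/\rho)/\rho$ reduces Theorem \ref{thm unique} to $\rho=1$. Let $s$ be a steady state of density $1$. We first show that it is nearly constant far from the axis. The moment argument is modeled on that of Bourgade, Mody and Pain \cite{BMP}.

\begin{lemma}\label{lem moments}
Let $\sigma(w)=s(w)+i\pi$ for $w\in\CC_+$. Then $\|\sigma(w)\|_{L^p}\le C\sqrt p/\Im w$ for all $p\ge1$.
\end{lemma}

\begin{proof}
Write $\eta=\Im w$ and $q=s(w)^2+\pi^2$. For an integer $p\ge1$ and $\epsilon>0$, let
\[ \varphi(v)=v^{p-1}(1+\epsilon v)^{-p-1},\qquad F=\bar q\,\varphi(|q|^2). \]
Since $F=O(|q|^{-3})$, Equation \ref{eq steady} extends to $F$ by a cutoff and dominated convergence. We have $v|\varphi'(v)|\le2p\,\varphi(v)$. By Equation \ref{eq kappa}, $|\mathcal D_wq|$ and $|\mathcal D_w\bar q|$ are at most $2(|q|+\pi^2)/\eta^2$. With $L=10p/\eta^2$, it follows that
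\[ \E[|q|^2\varphi]\le L\,\E[(|q|+\pi^2)\varphi],\qquad\text{hence}\qquad\E[|q|^2\varphi]\le(L^2+2\pi^2L)\,\E\varphi. \]
Letting $\epsilon\downarrow0$ and using induction on $p$ gives $\|q\|_{L^{2p}}^2\le L^2+2\pi^2L$. Because $\Im s\le0$, we have $|q|\ge|\sigma|\max(\pi,|\sigma|)$. Use $|\sigma|\le|q|/\pi$ if $L\le1$, and $|\sigma|\le|q|^{1/2}$ otherwise. In both cases $\|\sigma\|_{L^{2p}}\le C\sqrt L$.
\end{proof}

By Minkowski's inequality, the integral of $|\sigma|$ over a fixed finite collection of paths in $\CC_+$, of total hyperbolic length $L$, is sub-Gaussian:
\begin{equation}\label{eq subgaussian}
\E\exp\int|\sigma(w)|\,|dw|\le Ce^{CL^2}.
\end{equation}

Since $\Xi_s$ is integer-valued, $s=\xi'/\xi$ for a real entire function $\xi$ with only real zeros. (For the sine process, such random functions were studied in \cite{AW,CNN}.) Consider the ratios
\[ \Theta=\prod_{l=1}^\ell\frac{\xi(z_l)}{\xi(w_l)},\qquad z_l\in\CC,\quad w_l\in\CC\setminus\R. \]
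The modulus $|\xi(x+iy)|$ is even in $y$. It increases with $|y|$, because $\partial_y\log|\xi|=-\Im s$. For $\zeta=x+iy$, write $\zeta^+=x+i|y|$ and $\zeta^\sharp=x+i\max(|y|,1)$. Integrate $s=\sigma-i\pi$ along the geodesic from $w_l^+$ to $z_l^\sharp$. With $d$ the hyperbolic distance, Equation \ref{eq subgaussian} gives
\begin{equation}\label{eq ratio bound}
\E|\Theta|\le C\exp\Big(\pi\sum_l\big(|\Im z_l|-|\Im w_l|\big)+C\sum_ld(z_l^\sharp,w_l^+)^2\Big).
\end{equation}
In particular, $\E\Theta$ is holomorphic and may be differentiated under the expectation.

The next lemma linearizes the steady-state equation. Multiplying by a Cauchy determinant to obtain a flat diffusion operator is a device from supersymmetry, cf.\ \cite{Guhr}.

\begin{lemma}\label{lem box}
Let $\mathcal K=\det\big[(z_l-w_{l'})^{-1}\big]$ and $\Box=\sum_l(\partial_{z_l}^2-\partial_{w_l}^2)$. Then $\Box(\mathcal K\,\E\Theta)=0$.
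\end{lemma}

\begin{proof}
By analytic continuation in the $z_l$, we may assume that all the points are distinct and that each $z_l$ lies in the same half-plane as $w_l$. Then $\Theta=\exp\sum_l\int_{w_l}^{z_l}s$. Equation \ref{eq steady} extends to $F=\Theta$: approximate the integrals by Riemann sums and insert cutoffs. Lemma \ref{lem moments} and Equation \ref{eq kappa} keep all terms bounded in $L^2$ during this approximation.

List the variables as $\zeta_1,\ldots,\zeta_{2\ell}$, with signs $\varepsilon_a=1$ for the $z_l$ and $\varepsilon_a=-1$ for the $w_l$. Then
\[ \partial_a\Theta=\varepsilon_as(\zeta_a)\Theta,\qquad\partial_a^2\Theta=\big(s(\zeta_a)^2+\varepsilon_as'(\zeta_a)\big)\Theta,\qquad
\mathcal D_w\Theta=\Theta\sum_b\varepsilon_b\frac{s(w)-s(\zeta_b)}{w-\zeta_b}. \]
Take $w=\zeta_a$ in Equation \ref{eq steady}, multiply by $\varepsilon_a$, and sum over $a$. The terms $\pi^2$ cancel, leaving
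\[ \sum_a\varepsilon_a\partial_a^2\,\E\Theta+2\sum_a\sum_{b\ne a}\frac{\varepsilon_b}{\zeta_a-\zeta_b}\,\partial_a\E\Theta=0. \]
By Cauchy's formula, $\mathcal K=\pm\prod_{a<b}(\zeta_a-\zeta_b)^{\varepsilon_a\varepsilon_b}$, so the inner sum is $\varepsilon_a\partial_a\mathcal K/\mathcal K$. Moreover $\Box$ annihilates each term of the determinant $\mathcal K$. The product rule completes the proof.
\end{proof}

For the constant solution $s=\mp i\pi$ of Equation \ref{eq Burgers}, the backward characteristics leave the real axis vertically with speed $2\pi$. We move the variables along these lines, into the region where Lemma \ref{lem moments} is effective.

\begin{proposition}\label{prop unique}
Any two steady states $s,\tilde s$ of density $1$ have the same law.
\end{proposition}

\begin{proof}
We show that $\E\Theta=\E\tilde\Theta$ by induction on $\ell$, the case $\ell=0$ being trivial. Let
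\[ u=\mathcal K\,(\E\Theta-\E\tilde\Theta). \]
On a hyperplane $z_l=w_{l'}$ the ratios have only $\ell-1$ factors, so the second factor of $u$ vanishes and cancels the simple pole of $\mathcal K$. Thus $u$ is holomorphic on $\CC^\ell\times(\CC\setminus\R)^\ell$, and $\Box u=0$.

On the set where all $|\Im w_l|\ge1$, the function $u$ grows at most exponentially. Indeed, Equation \ref{eq ratio bound} shows this wherever all $|z_l-w_{l'}|\ge1$. Any $z_l$ is the center of a circle of radius at most $2\ell+2$ that keeps this distance from every $w_{l'}$, so the maximum principle gives the general case. By Cauchy's estimates, the derivatives of $u$ also grow at most exponentially where $|\Im w_l|\ge2$.

Fix a point $(z_l,w_l)_l$ in the latter set; constants may now depend on it. Let $X_l,X_l'$ be independent standard real Gaussians, with expectation $\mathbf E$. Since $\Box u=0$, the right side of
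\begin{equation}\label{eq heat}
u\big((z_l,w_l)_l\big)=\mathbf E\,u\big((z_l+i\sqrt{2t}\,X_l,\;w_l+\sqrt{2t}\,X_l')_l\big)
\end{equation}
has zero derivative in $t$. So the identity holds for all $t>0$.

Shift the line of integration of each $w$ variable away from the axis by $2\pi t$. This multiplies the modulus of its Gaussian weight by $e^{\pi^2t}$, while Equation \ref{eq ratio bound} supplies a factor $e^{-2\pi^2t}$. For each $z$ variable, use
\[ e^{-y^2/4t}\,e^{\pi|y|}=e^{\pi^2t}\,e^{-(|y|-2\pi t)^2/4t}. \]
The exponentials in $t$ cancel. Put
\[ z_l(t)=z_l\pm2\pi it+i\sqrt{2t}\,X_l,\qquad w_l(t)=w_l+2\pi it\,\mathrm{sgn}(\Im w_l)+\sqrt{2t}\,X_l'. \]
Summing over the $2^\ell$ choices of sign, we obtain
\[ |u|\le C\sum_\pm\mathbf E\Big[\big|\mathcal K\big((z_l(t),w_l(t))_l\big)\big|\,\exp\Big(C\sum_ld\big(z_l(t)^\sharp,w_l(t)^+\big)^2\Big)\Big]. \]

Each difference $z_l(t)-w_{l'}(t)$ is a planar Gaussian with density at most $1/(4\pi t)$. Its reciprocal therefore has $L^{3/2}$ norm at most $Ct^{-1/2}$. The $\ell$ differences in one term of the determinant are independent, so $\|\mathcal K\|_{L^{3/2}}\le Ct^{-\ell/2}$.

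For large $t$ we claim that $d(z_l(t)^\sharp,w_l(t)^+)\le C\log(2+|X_l|+|X_l'|)$. If $|X_l|,|X_l'|\le\sqrt t$, both points have heights comparable to $t$ and real parts $O(t)$, so the distance is bounded. Otherwise $t\le X_l^2+X_l'^2$, and the claim follows because both heights are at least $1$. The exponential factor is thus bounded in $L^3$. H\"older's inequality gives $|u|\le Ct^{-\ell/2}$, and so $u=0$ at the chosen point. By analyticity, $\E\Theta=\E\tilde\Theta$ everywhere.

Applying $\partial_{z_1}\cdots\partial_{z_\ell}$ at $z_l=w_l$ gives $\E\prod_ls(w_l)=\E\prod_l\tilde s(w_l)$. Since $\overline{s(w)}=s(\bar w)$, these are all the mixed moments. They determine the law by Lemma \ref{lem moments}.
\end{proof}

\subsection{The Proof of Theorem \ref{thm unique}}

It now suffices to exhibit one steady state of density $1$ whose measure is the sine process. We return to the circle. Let $V$ be Haar distributed in $\mathrm U(N)$, with eigenvalues $e^{2\pi iu_p/N}$, where $|u_p|\le N/2$. Put
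\[ \varphi_w(u)=\frac\pi N\cot\frac{\pi(w-u)}N,\qquad s(w)=\sum_p\varphi_w(u_p). \]
Then $s\in\mathcal S$, and $\Xi_s$ is the $N$-periodic extension of $\sum_p\delta_{u_p}$, which converges to the sine process. We have
\[ s(i)=-i\pi\Big(1+\frac2N\sum_{l\ge1}e^{-2\pi l/N}\Tr V^{-l}\Big). \]
The traces are orthogonal in $L^2$, with $\E|\Tr V^l|^2=\min(l,N)$. So $\E|s(i)|^2\le C$, and the laws of $s$ are tight.

The $u_p$ have density proportional to $\prod_{p<q}\sin^2(\pi(u_p-u_q)/N)$. Integrate by parts along the vector field $\sum_p\varphi_w(u_p)\partial_{u_p}$, using
\[ \varphi_w'=\varphi_w^2+\frac{\pi^2}{N^2},\qquad\big(\varphi_w(u)-\varphi_w(v)\big)\frac\pi N\cot\frac{\pi(u-v)}N=\varphi_w(u)\varphi_w(v)+\frac{\pi^2}{N^2}. \]
The result is exactly Equation \ref{eq steady} with $\rho=1$, except that $\kappa_s(w,w')$ is replaced by
\[ \int\frac{\varphi_w(u)}{(w'-u)^2}\,\Xi_s(du). \]
For $|u|\le N/2$ we have $\varphi_w(u)=(w-u)^{-1}+O(1/N)$. The points with $|u|>N/2$ contribute $O(1/N)$ to either integral. The discrepancy is therefore $O((1+|s(w')|)/N)$, and every limit in law is a steady state. Together with Proposition \ref{prop unique}, this proves Theorem \ref{thm unique}. \qed

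\subsection{The Proofs of Theorem \ref{thm main} and Corollary \ref{cor gaps}}

\begin{proof}[Proof of Theorem \ref{thm main}]
Suppose the theorem fails for some $\Phi$. Then there are $\epsilon>0$ and a subsequence along which the sets
\[ B_N=\big\{f(\lambda)\colon\lambda\in I,\ |\E\Phi(\Xi_{N,\lambda})-\E\Phi(\Xi_{\sin})|>\epsilon\big\} \]
have measure at least $2\epsilon$. The second part of Lemma \ref{lem Clark} gives $\int_J\E|s_N(i)|^{1/2}\,dE\le C$. So, for some $L$, the subsets $B_N'\subseteq B_N$ on which $\E|s_N(i)|^{1/2}\le L$ have measure at least $\epsilon$.

Choose a countable family of test functions, with rational points $w_l$, that is dense in the $C^1$ sense on compact sets. Since $a>0$, Corollary \ref{cor approximate} provides a further subsequence along which, for almost every $E\in J$,
\[ \E\big[(s_N(w)^2+\pi^2\rho(E)^2)F+\mathcal D_wF\big]\to0 \]
for every member of the family. The set of $E$ that lie in infinitely many $B_N'$ has measure at least $\epsilon$. Pick such a point $E=f(\lambda)$ outside the null set, and keep only those $N$ with $E\in B_N'$.

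The laws of $s_N$ are now tight, so we may assume that $s_N$ converges in law to some $s\in\mathcal S$. The integrand in Equation \ref{eq steady} is a bounded continuous function of $s$. Hence $s$ satisfies that equation for the countable family, and by continuity for all test functions. The weights $y_p/E$ in $\Xi_{s_N}$ tend to $1$ uniformly on compact sets. So $\sum_p\delta_{u_p}$ converges to $\Xi_s$, which is integer-valued. By Theorem \ref{thm unique}, $\sum_p\delta_{\rho(E)u_p}$ converges to $\Xi_{\sin}$.

By the choice of $f$, the points with bounded $u_p$ are those with bounded $N(\lambda_p-\lambda)$. For these,
\[ \rho(E)u_p=-Nn(\lambda)(\lambda_p-\lambda)+O(1/N). \]
The sine process is invariant under reflection, so $\Xi_{N,\lambda}$ converges to $\Xi_{\sin}$. This contradicts $E\in B_N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor gaps}]
Let $I_N$ be the image of $I$ under $\lambda\mapsto N\int_0^\lambda n$. Given $U$, let $\mathcal P_N$ be the law of $\sum_p\delta_{\tilde\lambda_p-x}$, where $x$ is uniform in $I_N$. By Theorem \ref{thm main}, the mean of the random measure $\mathcal P_N$ converges to the law of $\Xi_{\sin}$. So the $\mathcal P_N$ are tight. Every limit in law is almost surely translation invariant, since $|I_N|\to\infty$. The sine process is ergodic \cite{Soshnikov}, hence extreme among invariant laws. Therefore $\mathcal P_N$ converges to the law of $\Xi_{\sin}$ in probability.

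For $u>0$, apply this to the event that $[0,u]$ contains a point. Up to an error $O(u/N)$, its $\mathcal P_N$-probability is the left side of
\[ \frac1{|I_N|}\sum_{\lambda_p\in I}\min(\tilde\lambda_{p+1}-\tilde\lambda_p,\,u)\longrightarrow1-\mathrm D(u). \]
The number of terms is $(1+o(1))|I_N|$ in probability, by the weak convergence established in the proof of Lemma \ref{lem QE}. Both sides are concave in $u$, so their second derivatives converge vaguely on $(0,\infty)$, in probability. This says that the empirical distribution of the spacings converges vaguely to $\mathrm D''(u)\,du$. The limit is a probability measure, so the convergence is weak.
\end{proof}

\end{document}
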